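\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\HH{\mathbf{H}}
\def\cF{\mathcal{F}}

\title{Tilings and sparse hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 05C65, Secondary 05D05, 11B30, 51A20.}
\keywords{Brown--Erd\H{o}s--S\'os problem, grid-free hypergraph, tiled surface.}

\begin{document}

\begin{abstract}
We construct triple systems with $n$ vertices and $n^{2-o(1)}$ edges in which no nine vertices carry six edges, and in fact no $e+3$ vertices carry $e$ edges for any $3\le e\le 11$. The bound for six edges extends to every uniformity. This settles the first open case of the conjectured lower bound in the Brown--Erd\H{o}s--S\'os problem, as well as a problem of F\"uredi and Ruzsa. The construction rests on the cancellation over a tiled surface that underlies the master theorem of Fomin and Pylyavskyy.
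\end{abstract}

\maketitle

\rightline{\emph{Problems worthy of attack prove their worth by hitting back.}}
\rightline{\emph{-- Piet Hein}}

\section{Introduction}

The theory of sparse hypergraphs asks how large a set system can be if every small group of its members has to cover many points. It was launched by Brown, Erd\H{o}s and S\'os~\cite{BES}, and it has since become closely tied to additive combinatorics and coding theory.

Let $f_r(n,v,e)$ be the largest number of edges in an $r$-uniform hypergraph on $n$ vertices in which any $e$ distinct edges span more than $v$ vertices. For $v=e(r-2)+2$, this function has order~$n^2$~\cite{BES}. The central conjecture of the subject concerns the next value of~$v$. In the two-sided form recorded by Alon and Shapira~\cite{AS}, it says that for fixed $r,e\ge3$,
\begin{equation}
\label{eq:conjecture}
n^{2-o(1)}\le f_r(n,\,e(r-2)+3,\,e)=o(n^2).
\end{equation}
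For $e=3$, both halves were proved by Ruzsa and Szemer\'edi~\cite{RS} ($r=3$) and by Erd\H{o}s, Frankl and R\"odl~\cite{EFR} (all~$r$). Ge and Shangguan~\cite{GeS} proved the lower bound for $e=4,5,7,8$. For other values of~$e$, the best lower bound we know of is the probabilistic bound $\Omega(n^{2-1/(e-1)})$ of~\cite{BES}, improved by a logarithmic factor in~\cite{ST}.

The gap at $e=6$ is caused by a single configuration, the $3\times3$ \emph{grid}. F\"uredi and Ruzsa~\cite{FR} built linear $r$-uniform hypergraphs with $n^{2-o(1)}$ edges and with neither triangles nor $r\times r$ grids for every $r\ge4$, but for $r=3$ they reached only the exponent~$5/3$. Gishboliner and Shapira~\cite{GS} found grid-free linear triple systems with $\Omega(n^2)$ edges, and drew attention to the $(9,6)$-problem; see also~\cite{Po}. Systems that dense always contain triangles~\cite{RS}. The known ways to avoid triangles use linear equations, and the known ways to avoid grids use nonlinear ones. Can the two be combined?

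We show that they can. The simplest form of our result reads as follows.

\begin{theorem}
\label{th:nine-six}
There is a constant $C$ such that for all large~$n$, some linear triple system on $n$ vertices has at least $n^2\exp(-C(\log n)^{2/3})$ edges and contains neither a triangle nor a grid. Consequently $f_3(n,9,6)=n^{2-o(1)}$.
\end{theorem}

The same construction gives more:
\begin{itemize}
\item the lower bound in~\eqref{eq:conjecture} for $r=3$ and all $3\le e\le11$, attained by a single hypergraph (Theorem~\ref{th:eleven});
\item the lower bound in~\eqref{eq:conjecture} for $e=6$ and all~$r$ (Theorem~\ref{th:all-r}), which together with~\cite{EFR,GeS} covers all $r\ge3$ and all $e\le8$;
\item the exponent~$2$ for $3$-union-free triple systems (Corollary~\ref{cor:union-free}).
\end{itemize}

Our starting point is the work of Fomin and Pylyavskyy~\cite{FP} on incidence theorems. They attach to each tile of a closed surface a ratio of quantities that live on its sides. The product of these ratios telescopes, so if all of them but one are trivial, then so is the last. The grid is the tiled torus from which they obtain the theorem of Pappus, and this is why it resists linear constructions: its sixth edge comes for free. We turn the same cancellation against it. If the tiles carry nonzero ``curvature,'' then a closed surface can occur only when its total curvature vanishes. Our edges are strings of digits, and the curvature in each position is the cube of the preceding digit. The first position in which the edges of a grid differ is governed by linear equations, while the next position supplies one cubic equation. Together, these equations collapse the grid onto a triangle, which is excluded in the classical way.

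Our scope is limited in two respects. We prove nothing about the upper bound in~\eqref{eq:conjecture}. We also leave the lower bound open for $r=3$, $e\ge12$, and for $r\ge4$, $e\ge9$.

Section~\ref{sec:identity} sets up the cancellation identity, and Section~\ref{sec:hypergraph} presents the construction. Theorem~\ref{th:nine-six} is proved in Section~\ref{sec:first}. Sections~\ref{sec:eleven} and~\ref{sec:uniformity} treat larger configurations and higher uniformity; they can be read independently of each other.

\section*{Acknowledgments}

Besides~\cite{FP}, several ideas used here are due to others. Triangles are excluded by Behrend's sets~\cite{Be}, as in~\cite{RS,EFR}. The use of an algebraic identity to rule out nondegenerate grids goes back to~\cite{GS}, and the role of the grid in the case $e=6$ is explained in~\cite{GeS,GS}. Defining each coordinate in terms of the preceding ones is familiar from the graphs of Lazebnik and Ustimenko~\cite{LU}. The word ``curvature'' is borrowed from web geometry~\cite{BB}, where it measures the failure of a closely related figure to close up.

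\section{The master identity}
\label{sec:identity}

\begin{definition}
A hypergraph is \emph{linear} if two distinct edges share at most one vertex. A \emph{triangle} consists of three edges whose pairwise intersections are three distinct vertices. A \emph{grid} consists of three pairwise disjoint edges $A_1,A_2,A_3$ and three pairwise disjoint edges $B_1,B_2,B_3$ such that every $A_a$ meets every~$B_b$ in exactly one vertex.
\end{definition}

In a triple system, a grid has six edges and nine vertices.

\begin{definition}
A \emph{closed chain} in a triple system is an assignment of integers $w(E)$ to its edges such that $\sum_{E\ni v}w(E)=0$ for every vertex~$v$.
\end{definition}

\begin{example}
\label{eg:torus}
Tile a closed surface by black and white triangles, so that tiles with a common side have different colors. Form a triple system whose vertices are the sides and whose edges are the tiles. The weights $+1$ on black tiles and $-1$ on white tiles form a closed chain.

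In particular, cut a regular hexagon into six triangles along its long diagonals, and glue its opposite sides. On the resulting torus, each black tile shares one side with each white tile, so we get the grid. This is the triangulation that yields the Pappus theorem in \cite[Section~8]{FP}.
\end{example}

The following statement is the additive form of the cancellation in the proof of \cite[Theorem~2.6]{FP}.

\begin{proposition}
\label{pr:stokes}
Let $\xi$ be a function from the vertices of a triple system to an abelian group. Define the \emph{curvature} of an edge by $\kappa(E)=\sum_{v\in E}\xi(v)$. Then $\sum_E w(E)\kappa(E)=0$ for every closed chain~$w$.
\end{proposition}

\begin{proof}
The coefficient of $\xi(v)$ in this sum is $\sum_{E\ni v}w(E)=0$.
\end{proof}

\begin{remark}
Suppose that the edges are defined by one linear equation, say $\kappa(E)=0$ over a field. A triangle then has $6$ unknowns and $3$ equations. Up to translations and dilations, it has only one shape, and a single shape can be excluded by Behrend's method. A grid has $9$ unknowns and $6$ equations, which suggests the same conclusion. But by Proposition~\ref{pr:stokes}, one of the six equations is redundant, so grids come in a one-parameter family of shapes. The construction below restores the missing equation.
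\end{remark}

\section{The construction}
\label{sec:hypergraph}

Fix $r\ge3$, distinct integers $\lambda_1,\dots,\lambda_r$, and an integer $K\ge\max|\lambda_i-\lambda_j|$. For $r=3$, one can take $\lambda_i=i-1$ and $K=2$. Throughout, $p$ is a prime that is sufficiently large in terms of these data. In particular, $p>\max(K,3)$.

\section*{Behrend sets}

\begin{lemma}[cf.\ \cite{Be,EFR}]
\label{lem:behrend}
There is a set $S\subset\FF_p$ of size at least $p\exp(-O_K(\sqrt{\log p}))$ with the following property. If $\alpha,\beta,\gamma$ are nonzero integers of absolute value at most~$K$ with $\alpha+\beta+\gamma=0$, and if $s,s',s''\in S$ satisfy $\alpha s+\beta s'+\gamma s''=0$, then $s=s'=s''$.
\end{lemma}

\begin{proof}
Put $d=\lceil\sqrt{\log p}\,\rceil$ and $D=\lfloor p^{1/d}/K\rfloor$. Consider the integers with $d$ digits in base~$KD$, all digits lying in $\{0,\dots,D-1\}$. At least $D^d/(dD^2)$ of them have the same sum of squared digits. Let $S$ consist of these; it has the required size.

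After permuting terms and changing signs, the equation reads $\alpha s+\beta s'=(\alpha+\beta)s''$ with $\alpha,\beta>0$ and $\alpha+\beta\le K$. There are no carries, and both sides are less than $(KD)^d\le p$. So the equation holds for the digit vectors. These lie on a sphere, and strict convexity forces them to coincide.
\end{proof}

We fix such a set $S$ from now on.

\section*{Two lemmas in the plane}

For a point $P=(x,y)\in\FF_p^2$, write $y(P)=y$ and $\ell_i(P)=x+\lambda_iy$. Call two points \emph{$i$-aligned} if $\ell_i$ takes the same value on them. We will use two evident facts:
\begin{itemize}
\item[(A1)] points that are both $i$-aligned and $j$-aligned, with $i\ne j$, coincide;
\item[(A2)] aligned points with the same $y$-coordinate coincide.
\end{itemize}
Given three distinct indices $i,j,k$, set $\mu_i=1/((\lambda_i-\lambda_j)(\lambda_i-\lambda_k))$, and define $\mu_j,\mu_k$ likewise. With sums taken over $h\in\{i,j,k\}$, we have
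\begin{equation}
\label{eq:mu}
\sum\mu_h=0,\qquad \sum\mu_h\lambda_h=0,\qquad \sum\mu_h\lambda_h^2=1.
\end{equation}

\begin{lemma}
\label{lem:triangle}
Let $i,j,k$ be distinct, and let $P,Q,R\in\FF_p\times S$. If $P,Q$ are $i$-aligned, $Q,R$ are $j$-aligned, and $R,P$ are $k$-aligned, then $P=Q=R$.
\end{lemma}

\begin{proof}
Adding the three equations eliminates the $x$-coordinates and leaves
\[
(\lambda_i-\lambda_k)\,y(P)+(\lambda_j-\lambda_i)\,y(Q)+(\lambda_k-\lambda_j)\,y(R)=0.
\]
Now apply Lemma~\ref{lem:behrend} and~(A2).
\end{proof}

\begin{lemma}
\label{lem:grid}
Let $c$ be a $3\times3$ Latin square on three indices $i,j,k$. Let $P_1,P_2,P_3$, $Q_1,Q_2,Q_3$ be points of $\FF_p\times S$ such that $P_a$ and~$Q_b$ are $c(a,b)$-aligned for all $a,b$. If
\begin{equation}
\label{eq:cubes}
\sum_a y(P_a)^3=\sum_b y(Q_b)^3,
\end{equation}
then all six points coincide.
\end{lemma}

\begin{proof}
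For each $h\in\{i,j,k\}$, the form $\ell_h$ takes the same multiset of values on the~$P_a$ as on the~$Q_b$. We have $y=(\ell_i-\ell_j)/(\lambda_i-\lambda_j)$ and, by~\eqref{eq:mu}, $y^2=\sum\mu_h\ell_h^2$. Hence \eqref{eq:cubes} also holds with the exponent $3$ replaced by $1$ or~$2$. By Newton's identities, the multisets $\{y(P_a)\}$ and $\{y(Q_b)\}$ are equal. Renumber the~$Q_b$ so that $y(P_a)=y(Q_a)$. Then $P_a=Q_a$ by~(A2), so $P_a$ and~$P_b$ are $c(a,b)$-aligned.

If two of the $P_a$ coincide, say $P_1=P_2$, then $P_3$ is aligned with this point in the two directions $c(1,3)\neq c(2,3)$, and we are done by~(A1). If the $P_a$ are distinct, then $c(a,b)=c(b,a)$ by~(A1). Therefore $c(1,2)$, $c(2,3)$, $c(3,1)$ are distinct, contradicting Lemma~\ref{lem:triangle}.
\end{proof}

\section*{The hypergraph}

\begin{definition}
\label{def:H}
Let $m\ge1$. The $r$-partite $r$-uniform hypergraph $\HH$ has parts $V_1,\dots,V_r$, each a copy of~$\FF_p^{m+1}$. It has one edge $E$ for every string
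\[
\bigl((x_1,y_1),\dots,(x_m,y_m)\bigr)\in(\FF_p\times S)^m.
\]
The vertex $v_i(E)\in V_i$ of this edge has coordinates
\begin{equation}
\label{eq:vertex}
v_i(E)_t=x_t+\lambda_i\,y_t+\lambda_i^2\,y_{t-1}^3\qquad(t=1,\dots,m+1),
\end{equation}
where $y_0=x_{m+1}=y_{m+1}=0$.
\end{definition}

The string can be recovered, one position at a time, from any two vertices of~$E$. So different strings give different edges, and $\HH$ is linear. We write $y_t(E)$ for the entry $y_t$ of the string of~$E$.

\begin{proposition}
\label{pr:size}
For all large $n$, one can choose $m$ and~$p$, with $p\to\infty$ as $n\to\infty$, so that $\HH$ has at most $n$ vertices and at least $n^2\exp(-O_{r,K}((\log n)^{2/3}))$ edges.
\end{proposition}

\begin{proof}
Take $m=\lceil(\log n)^{1/3}\rceil$ and a prime $p$ with $\frac12(n/r)^{1/(m+1)}\le p\le(n/r)^{1/(m+1)}$. There are $rp^{m+1}\le n$ vertices. The number of edges is
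\[
(p|S|)^m\ge (n/r)^2\,4^{-(m+1)}\,p^{-2}\exp\bigl(-O_K(m\sqrt{\log p})\bigr).
\]
It remains to note that $\log p\le(\log n)^{2/3}$.
\end{proof}

\begin{definition}
Let $\cF$ be a family of at least two edges of~$\HH$. Its \emph{leading position} is the least $t$ at which the strings of these edges do not all agree. The \emph{leading point} of $E\in\cF$ is the entry $(x_t,y_t)$ of its string in that position.
\end{definition}

By definition, the leading points of a family are not all equal. Each configuration will be excluded by showing that they would have to be.

\begin{theorem}
\label{th:master}
Let $\cF$ be a family of at least two edges of~$\HH$, with leading position~$t$.
\begin{itemize}
\item[(a)] Two edges $E,E'\in\cF$ have $i$-aligned leading points if and only if $v_i(E)_t=v_i(E')_t$. In particular, this holds if they share a vertex in~$V_i$.
\item[(b)] Let $i,j,k$ be distinct. If integer weights $w(E)$, $E\in\cF$, form a closed chain on the triples $\{v_i(E),v_j(E),v_k(E)\}$, then $\sum_E w(E)\,y_t(E)^3=0$.
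\end{itemize}
\end{theorem}

\begin{proof}
Part (a) follows from~\eqref{eq:vertex}, since $y_{t-1}$ is constant on~$\cF$. By \eqref{eq:mu} and~\eqref{eq:vertex},
\begin{equation}
\label{eq:curvature}
\mu_i\,v_i(E)_s+\mu_j\,v_j(E)_s+\mu_k\,v_k(E)_s=y_{s-1}(E)^3\qquad(1\le s\le m+1).
\end{equation}
Take $s=t+1$, and put $\xi(v)=\mu_hv_{t+1}$ for $v\in V_h$. The curvature of~$E$ is then $y_t(E)^3$, so (b) follows from Proposition~\ref{pr:stokes}.
\end{proof}

\section{First applications}
\label{sec:first}

\section*{Triangles and grids}

\begin{proposition}
\label{pr:no-grid}
The hypergraph $\HH$ contains no triangle. It also contains no grid whose nine intersection vertices lie in only three of the parts~$V_i$.
\end{proposition}

\begin{proof}
The three intersection vertices of a triangle lie in three different parts. By Theorem~\ref{th:master}(a) and Lemma~\ref{lem:triangle}, the leading points of its edges coincide, which is impossible.

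In a grid, let $A_a\cap B_b$ lie in~$V_{c(a,b)}$. An edge has one vertex in each part, so no row or column of~$c$ has a repeated entry. If only three parts occur, then $c$ is a Latin square. Within these three parts, the weights $w(A_a)=1$, $w(B_b)=-1$ form the closed chain of Example~\ref{eg:torus}. By Theorem~\ref{th:master}, the six leading points satisfy all the hypotheses of Lemma~\ref{lem:grid}. So they coincide, again a contradiction.
\end{proof}

\section*{The $(9,6)$-problem}

The next lemma is essentially known, cf.~\cite{GeS}.

\begin{lemma}
\label{lem:mantel}
In a linear triangle-free $r$-uniform hypergraph, suppose that $e$ edges span at most $e(r-2)+3$ vertices, where $3\le e\le6$. Then $e=6$, and these edges form a grid.
\end{lemma}

\begin{proof}
Let $\deg v$ count the given edges through~$v$. Summing over the spanned vertices, we have $\sum(\deg v-1)\ge2e-3$. Define a graph $\Gamma$ on the $e$ given edges as follows: for each~$v$, join one of the edges through~$v$ to all the other edges through~$v$. By linearity, $\Gamma$ is simple and has at least $2e-3$ edges.

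The graph $\Gamma$ has no $3$-cycle. Indeed, if two sides of a $3$-cycle came from the same~$v$, then by linearity so would the third, although $v$ contributes only a star. If the sides came from three different vertices, the hypergraph would contain a triangle. By Mantel's theorem, $2e-3\le e^2/4$. Thus $e=6$, and the equality case gives $\Gamma=K_{3,3}$.

Suppose that $\deg v\ge3$. Let $E',E''$ be two leaves of the star of~$v$. In $K_{3,3}$, they have a common neighbor $F$ other than the center of that star. The edge $F$ does not contain~$v$, since otherwise $FE'$ would belong to the star. Then $E',E'',F$ form a triangle. Hence all degrees are at most~$2$, and the six edges form a grid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nine-six}]
Take $r=3$, and add isolated vertices to~$\HH$ if needed. The first claim follows from Propositions~\ref{pr:size} and~\ref{pr:no-grid}. By Lemma~\ref{lem:mantel}, no nine vertices of~$\HH$ carry six edges. In the other direction, six triples through a common pair span only eight vertices, so $f_3(n,9,6)=O(n^2)$.
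\end{proof}

\section*{Union-free families}

A family of sets is \emph{$3$-union-free} if different subfamilies with at most three members have different unions. The following result improves the exponent $5/3$ of~\cite{FR}.

\begin{corollary}
\label{cor:union-free}
The largest $3$-union-free triple system on $n$ vertices has $n^{2-o(1)}$ edges.
\end{corollary}

\begin{proof}
Suppose that two different subfamilies $\mathcal A,\mathcal B$ of~$\HH$, each with at most three members, have the same union. We may assume that some $A\in\mathcal A$ is not in~$\mathcal B$. By linearity, $\mathcal B$ has three members, which meet $A$ in its three vertices. They are pairwise disjoint, since $\HH$ has no triangle. The union therefore has nine vertices, so $\mathcal A$ also consists of three disjoint edges. None of them is in~$\mathcal B$, because every member of $\mathcal B$ meets~$A$. We get six edges on nine vertices, which is impossible.

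Conversely, no edge of a $3$-union-free system is covered by two others. So every edge contains a pair that lies in no other edge, and there are at most $\binom n2$ edges.
\end{proof}

\section{Up to eleven edges}
\label{sec:eleven}

\begin{theorem}
\label{th:eleven}
Let $r=3$. For $3\le e\le11$, any $e$ edges of\/ $\HH$ span at least $e+4$ vertices. Hence $f_3(n,e+3,e)=n^{2-o(1)}$ for these~$e$.
\end{theorem}

The second claim follows from the first as in the proof of Theorem~\ref{th:nine-six}. To prove the first, we list the smallest possible counterexamples and then collapse each of them.

\section*{Minimal configurations}

Take a counterexample with $e$ as small as possible. By Lemma~\ref{lem:mantel}, $e\ge4$. Minimality implies that the edges span exactly $e+3$ vertices, and that each of these vertices lies in at least two of the edges.

Choose a part $V_i$ containing the fewest of these vertices, and call the vertices in it \emph{colors}. Since $e+3\le14$, there are $q\le4$ colors. View each triple as a colored edge of a bipartite graph~$G$ on the other two parts. This graph is simple, has $e$ edges and $e+3-q$ vertices, and has minimum degree at least~$2$. Since $\HH$ is linear and triangle-free,
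\begin{equation}
\label{eq:strong}
\text{the edges of any path of length at most $3$ in $G$ have distinct colors.}
\end{equation}
In particular, $\deg u+\deg v-1\le q$ for every edge~$uv$, so $q\ge3$.

If $q=3$, then $G$ is a union of even cycles. By~\eqref{eq:strong}, the colors along each cycle have period~$3$. Since $e\le11$, the cycle is a hexagon whose opposite edges have the same color. This is a grid, so $q=3$ is impossible.

\begin{lemma}
\label{lem:theta}
If $q=4$, then some component of $G$ consists of three internally disjoint paths from a vertex~$u$ to a vertex~$u'$. The sequences of colors along these paths have one of the following two forms:
\begin{align}
\label{eq:333}
&(a,d,b),\quad (b,d,c),\quad (c,d,a);\\
\label{eq:244}
&(a,d,d',b),\quad (b,d,d',a),\quad (d',d).
\end{align}
In each form, different letters denote different colors.
\end{lemma}

\begin{proof}
All degrees in $G$ are $2$ or~$3$, and $G$ has one more edge than it has vertices. So exactly two vertices $u,u'$ have degree~$3$. They are nonadjacent and lie in the same component. Let $d$ and $d'$ be the colors missing at $u$ and~$u'$, respectively. By~\eqref{eq:strong}, the second edge of every path starting at~$u$ has color~$d$, and similarly for $u'$ and~$d'$.

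A cycle through just one of $u,u'$ therefore has length at least~$6$. If there is one such cycle, then there are two disjoint ones, contradicting $e\le11$. So the component consists of three paths from $u$ to~$u'$, whose lengths are at least~$2$ and have the same parity.

A path of length $3$ forces $d=d'$. A path of length $2$, $4$ or~$5$ forces $d\ne d'$, by~\eqref{eq:strong}. At most one path has length~$2$, since its first edge must have color~$d'$. As $e\le11$, the lengths are $(3,3,3)$ or $(4,4,2)$.

In the first case, each of the three colors other than~$d$ occurs once at~$u$ and once at~$u'$, and never twice on the same path. This gives~\eqref{eq:333}. In the second case, the short path is $(d',d)$, and the long ones begin and end with the two remaining colors $a,b$. A path $(a,d,d',a)$ would form a grid together with the short path. This leaves~\eqref{eq:244}.
\end{proof}

\section*{Collapsing the two configurations}

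\begin{proof}[Proof of Theorem~\ref{th:eleven}]
Let $\cF$ be the family of edges of the component in Lemma~\ref{lem:theta}, and let $t$ be its leading position. For a vertex $v\in V_h$ of~$\cF$, put $\xi(v)=\mu_hv_t$. By~\eqref{eq:curvature}, the sum of $\xi$ over an edge has the same value $\kappa$ for all edges of~$\cF$. By Theorem~\ref{th:master}(a) and~(A1), the values of $\xi$ on an edge determine its leading point.

Consider~\eqref{eq:333}. The alternating sum of the equations along the first path gives
\[
\xi(a)+\xi(b)=\kappa+\xi(d)-\xi(u)-\xi(u').
\]
The other two paths give the same value for $\xi(b)+\xi(c)$ and for $\xi(c)+\xi(a)$. Hence $\xi(a)=\xi(b)=\xi(c)$. Starting from~$u$, we see that the three paths carry the same values of~$\xi$, and so the same leading points $R_1,R_2,R_3$. The pairs $R_1R_2$, $R_2R_3$, $R_3R_1$ are aligned in three different directions, the last pair because $\xi(a)=\xi(b)$. By Lemma~\ref{lem:triangle}, all leading points coincide, a contradiction.

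Now consider~\eqref{eq:244}. The alternating sums along the first and third paths give
\[
\xi(u)-\xi(u')+\xi(a)-\xi(d)+\xi(d')-\xi(b)=0=\xi(u)-\xi(u')+\xi(d')-\xi(d).
\]
Hence $\xi(a)=\xi(b)$, and the two long paths have the same leading points $R_1,R_2,R_3,R_4$. Let $R_5$ and~$R_6$ be the leading points of the edges of the short path at $u'$ and~$u$, respectively. In the hexagon $R_1\cdots R_6$, consecutive points are aligned alternately in two directions, and opposite points are aligned in the third. So $R_1,R_3,R_5$ and $R_2,R_4,R_6$ are aligned according to a Latin square.

Starting from~$u$, give the edges of each long path the weights $1,-1,1,-1$, and give the edges of the short path the weights $-2,2$. This is a closed chain. By Theorem~\ref{th:master}(b),
\[
2\bigl(y(R_1)^3-y(R_2)^3+y(R_3)^3-y(R_4)^3+y(R_5)^3-y(R_6)^3\bigr)=0.
\]
Lemma~\ref{lem:grid} shows that all leading points coincide, a contradiction.
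\end{proof}

\section{Higher uniformity}
\label{sec:uniformity}

\begin{theorem}
\label{th:all-r}
For every $r\ge3$ and all large~$n$, some linear $r$-uniform hypergraph on $n$ vertices has at least $n^2\exp(-O_r((\log n)^{2/3}))$ edges and contains neither a triangle nor a grid. Hence $f_r(n,6(r-2)+3,6)=n^{2-o(1)}$.
\end{theorem}

It remains to exclude grids whose intersection vertices lie in more than three parts. We will see that for generic~$\lambda_i$, none of their equations is redundant, so Behrend's method applies to them directly.

\section*{Non-Latin colorings}

A \emph{coloring} is a $3\times3$ array $c$ with entries in $\{1,\dots,r\}$ and with no repeated entry in any row or column. We also view it as a proper edge coloring of~$K_{3,3}$. It is \emph{Latin} if it uses only three colors. To each coloring we associate the system
\begin{equation}
\label{eq:system}
\ell_{c(a,b)}(P_a)=\ell_{c(a,b)}(Q_b)\qquad(1\le a,b\le3)
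\end{equation}
of nine linear equations in the twelve coordinates of the points $P_a,Q_b$.

\begin{lemma}
\label{lem:rank}
Regard $\lambda_1,\dots,\lambda_r$ as indeterminates. If $c$ is not Latin, then \eqref{eq:system} has rank~$9$ over $\QQ(\lambda_1,\dots,\lambda_r)$.
\end{lemma}

\begin{proof}
Write $\lambda_{ab}=\lambda_{c(a,b)}$, and suppose that $(\omega_{ab})$ is a nontrivial dependence among the equations. Then the sums of $\omega_{ab}$ and of $\omega_{ab}\lambda_{ab}$ vanish along every row and every column. As in~\eqref{eq:mu}, this means that for some $\rho_a$ and~$\sigma_b$,
\[
\omega_{ab}=\frac{\rho_a}{\prod_{b'\ne b}(\lambda_{ab}-\lambda_{ab'})}=\frac{\sigma_b}{\prod_{a'\ne a}(\lambda_{ab}-\lambda_{a'b})}.
\]
Since some $\omega_{ab}$ is nonzero, all the $\rho_a$ and $\sigma_b$ are nonzero, and
\begin{equation}
\label{eq:T}
T_{ab}:=\frac{\prod_{a'\ne a}(\lambda_{ab}-\lambda_{a'b})}{\prod_{b'\ne b}(\lambda_{ab}-\lambda_{ab'})}=\frac{\sigma_b}{\rho_a}.
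\end{equation}

Fix two colors $i\ne j$. The edges with these colors form a subgraph $G_{ij}$ of~$K_{3,3}$, whose components are paths and cycles. Call a path component \emph{long} if it has at least two edges. The order of $T_{ab}$ along $\lambda_i-\lambda_j$ is nonzero exactly when $(a,b)$ is an end edge of a long component. By~\eqref{eq:T}, these are also the edges for which $\rho_a$ and $\sigma_b$ have different orders. So if there are any such edges, their removal disconnects~$K_{3,3}$, and there are at least three of them. There are only six vertices, so we conclude:
\begin{equation}
\label{eq:kempe}
\parbox{0.8\textwidth}{either $G_{ij}$ has no long component, or it consists of two disjoint paths with two edges each.}
\end{equation}

By~\eqref{eq:kempe}, two colors that meet at a vertex each occur at least twice. So every color that occurs does so two or three times. As $c$ is not Latin, the multiplicities are $3,2,2,2$. Permute the columns so that the color $i$ of multiplicity~$3$ fills the diagonal. For every other color~$j$ that occurs, $G_{ij}$ has five edges, so by~\eqref{eq:kempe} it contains a $4$-cycle. Thus the array is symmetric. Put $\alpha=\lambda_{12}$, $\beta=\lambda_{13}$, $\gamma=\lambda_{23}$. Then $T_{11}=T_{22}=T_{33}=1$, whereas
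\[
T_{12}\,T_{23}\,T_{31}=\frac{\alpha-\gamma}{\alpha-\beta}\cdot\frac{\gamma-\beta}{\gamma-\alpha}\cdot\frac{\beta-\alpha}{\beta-\gamma}=-1.
\]
This contradicts~\eqref{eq:T}, which gives $T_{12}T_{23}T_{31}=T_{11}T_{22}T_{33}$.
\end{proof}

\begin{remark}
The last step plays the same role as the anticoherent hexagon of \cite[Section~10]{FP}: all factors cancel in pairs, and only a sign survives.
\end{remark}

By avoiding the zeros of finitely many nonzero polynomials, we now choose distinct integers $\lambda_1,\dots,\lambda_r$ such that
\begin{itemize}
\item the system \eqref{eq:system} has rank~$9$ over~$\QQ$ for every non-Latin coloring;
\item $\lambda_g+\lambda_h\ne\lambda_i+\lambda_j$ whenever $\{g,h\}\cap\{i,j\}=\varnothing$ (we allow $g=h$ and $i=j$).
\end{itemize}

\begin{lemma}
\label{lem:three-values}
For every non-Latin coloring, \eqref{eq:system} has an integer solution in which the six points have at least three different $y$-coordinates.
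\end{lemma}

\begin{proof}
The solution space has dimension~$3$, and the solutions with all six points equal form a subspace of dimension~$2$. Take an integer solution outside this subspace. By~(A2), its $y$-coordinates are not all equal. Suppose that they take exactly two values. Call an edge of~$K_{3,3}$ \emph{mixed} if its endpoints have different $y$-coordinates.

For a $4$-cycle $R_1R_2R_3R_4$ with colors $i_1,\dots,i_4$, we have $\sum_s\lambda_{i_s}(y(R_s)-y(R_{s+1}))=0$, with indices taken modulo~$4$. The cycle has an even number of mixed edges. If it has exactly two and they are adjacent, then two adjacent edges have the same color, which is false. If all four are mixed, then $\lambda_{i_1}+\lambda_{i_3}=\lambda_{i_2}+\lambda_{i_4}$, contrary to our choice. Any two adjacent edges of~$K_{3,3}$ lie on a $4$-cycle, so the mixed edges form a matching. But removing a matching leaves $K_{3,3}$ connected, a contradiction.
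\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all-r}]
For every non-Latin coloring~$c$, fix a solution $W_c$ as in Lemma~\ref{lem:three-values}. Choose $K$ to be at least as large as all $|\lambda_i-\lambda_j|$ and all differences between $y$-coordinates within any~$W_c$. Let $p$ be so large that all the corresponding systems~\eqref{eq:system} still have rank~$9$ over~$\FF_p$. These choices depend only on~$r$.

By Proposition~\ref{pr:no-grid}, it suffices to exclude a grid in~$\HH$ whose coloring $c$ is not Latin. By Theorem~\ref{th:master}(a), its leading points solve~\eqref{eq:system} over~$\FF_p$. They therefore form a translate of $sW_c$ for some $s\in\FF_p$. Select three points of~$W_c$ with distinct $y$-coordinates $z_1,z_2,z_3$, and let $R_1,R_2,R_3$ be the corresponding leading points. Then
\[
(z_2-z_3)\,y(R_1)+(z_3-z_1)\,y(R_2)+(z_1-z_2)\,y(R_3)=0.
\]
Lemma~\ref{lem:behrend} gives $y(R_1)=y(R_2)$, so $s=0$. Thus all the leading points coincide, a contradiction.

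Proposition~\ref{pr:size} and Lemma~\ref{lem:mantel} now yield the lower bound on $f_r(n,6(r-2)+3,6)$. The upper bound $O(n^2)$ holds because six edges through a common pair span at most $6(r-2)+2$ vertices.
\end{proof}

\begin{problem}
Is $f_3(n,15,12)=n^{2-o(1)}$? This is the first case in which a minimal configuration can have five vertices in each part, so the classification in Section~\ref{sec:eleven} no longer suffices.
\end{problem}

\begin{problem}
Can the exponent $2/3$ of the logarithm in Theorem~\ref{th:nine-six} be lowered to~$1/2$, as in the $(6,3)$-problem? Our bound balances two losses: one Behrend set in each of the $m$ positions, and one extra position that carries the last cubic equation.
\end{problem}

\end{document}
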